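\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newt€heorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\map}{\mathfrak{m}}
\newcommand{\disk}{\mathcal{D}}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\dg}{d_{\mathfrak{g}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\sz}{\mathsf{s}}
\newcommand{\ar}{\mathsf{a}}

\title{Subsequential scaling limits of random planar maps\\ coupled to a dilute $O(n)$ loop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

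\begin{document}
\maketitle

\begin{abstract}
We study the graph distance on Boltzmann planar maps coupled to a rigid $O(n)$ loop model, at any dilute critical point with $n\in(0,2)$. We prove that the map of perimeter $2p$, with distances divided by $p^{2/d_\gamma}$, is tight for the Gromov--Hausdorff topology, and that every subsequential limit is bi-Lipschitz equivalent to the $\gamma$-Liouville quantum gravity disk, with a deterministic constant. Here $\gamma$ is the value predicted by Kostov and $d_\gamma$ is the dimension of Liouville quantum gravity. In particular the limits are topological disks of Hausdorff dimension $d_\gamma$, and the power law for distances has no logarithmic correction.

The proof runs Budd's peeling process side by side with the exploration of a conformal loop ensemble on a quantum disk. The main step is a renormalization of the bi-Lipschitz constant. It rests on the fact that paths gain almost nothing from shortcuts placed along the carpets of the loop ensemble.
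\end{abstract}

\section{Introduction}

\subsection{Motivation}

Large uniform planar maps converge to the Brownian sphere \cite{LG,Mie}. Maps weighted by a critical statistical system should converge instead to Liouville quantum gravity (LQG), with a parameter $\gamma\in(0,2)$ that depends on the system. The candidate limits are known to exist. LQG carries a canonical metric \cite{DDDF,GM}, whose Hausdorff dimension $d_\gamma$ increases strictly with $\gamma$ and equals $4$ at $\gamma=\sqrt{8/3}$ \cite{DG,GP}.

On the discrete side, the exponent $d_\gamma$ was identified in \cite{GHS,DG} for maps encoded by a two-dimensional walk with independent steps. Recent preprints \cite{OAI} announce metric convergence for spanning-tree and Fortuin--Kasteleyn maps, whose interfaces are in the dense phase of the $O(n)$ model. All these models come with a mating-of-trees bijection. No such bijection is known for the dilute phase of the $O(n)$ model \cite{Kos}, which contains the Ising spin interfaces at $n=1$.

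For the rigid $O(n)$ model of Borot, Bouttier and Guitter \cite{BBG}, scaling limits are known for the loop lengths \cite{CCM}, the volume \cite{ADH} and the metric of the gasket \cite{LGM,CMR}. Budd \cite{Budd} constructed a peeling process for this model. He showed that in the dilute phase, once all loops are contracted, the first passage distance from the boundary to a marked vertex is of order $p^b$, where $2p$ is the perimeter and $n=2\cos\pi b$. Paths that are not allowed to cross loops have length of order $p^{1/2}$. The true graph distance lies between these two regimes, since geodesics cross loops at all scales. It is the subject of this paper.

\subsection{Main results}

\subsubsection{The model}

A \emph{loop-decorated map} is a rooted bipartite planar map with a set of disjoint simple loops on its dual. The loops avoid the root face, visit only quadrangles, and cross them through opposite sides. A loop of length $k$ has weight $ng^k$, and any other non-root face of degree $2k$ has weight $q_k$. Let $F^{(p)}$ be the total weight of the loop-decorated maps whose root face has degree $2p$.

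We fix $n\in(0,2)$, $g>0$ and a finitely supported sequence $(q_k)$ in the \emph{non-generic critical dilute} phase. This means that
\[
F^{(p)}\sim C g^{-p}p^{-2-b},\qquad b=\tfrac1\pi\arccos\tfrac n2 .
\]
These parameters are described explicitly in \cite{BBG} and \cite[Theorem 2]{Budd}. Let $\map_p$ be the random loop-decorated map of perimeter $2p$ with law proportional to the weight. Let $\dgr$ be its graph distance, for which all edges are available. We put
\[
\theta=1+b\in(1,\tfrac32),\qquad \gamma=2/\sqrt\theta,\qquad d=d_\gamma>4,\qquad s=2/d<\tfrac12 .
\]

\subsubsection{Scaling limits}

Let $(\disk_1,D)$ be the $\gamma$-quantum disk of unit boundary length \cite{DMS}, including its boundary, with the LQG metric.

\begin{theorem}\label{thm:main}
There is a deterministic $\kappa<\infty$ with the following property. For each $p$ one can couple $\map_p$ with $\disk_1$, and find a correspondence $\mathcal R_p$ between the vertices of $\map_p$ and the points of $\disk_1$, such that
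\[
\kappa^{-1}D(x,y)-\eps_p\ \le\ p^{-2/d_\gamma}\,\dgr(v,w)\ \le\ \kappa\, D(x,y)+\eps_p
\qquad\text{for all }(v,x),(w,y)\in\mathcal R_p ,
\]
where $\eps_p\to0$ in probability.
\end{theorem}

\begin{corollary}\label{cor:main}
The spaces $(\map_p,p^{-2/d_\gamma}\dgr)$ are tight for the Gromov--Hausdorff topology. Every subsequential limit has the law of $(\disk_1,\widetilde D)$ for a random metric $\widetilde D$ with $\kappa^{-1}D\le\widetilde D\le\kappa D$. It is almost surely homeomorphic to the closed disk and has Hausdorff dimension $d_\gamma$.
\end{corollary}

The full conjecture says that $\widetilde D$ is a constant multiple of $D$. We do not prove this, and we do not treat the dense phase.

\subsubsection{Ideas of the proof}

Miller, Sheffield and Werner \cite{MSW} showed that the exploration of a conformal loop ensemble (CLE) on a quantum disk is driven by the stable processes that arise as limits of the peeling process. We turn this analogy into a coupling. Comparing distances through a coupling of boundary lengths is the idea of \cite{GHS}. Our coupling, however, is accurate only between the scales $p^{1-c}$ and $p$. We therefore apply it around every vertex and at finitely many scales, and obtain a comparison of the metrics up to factors $p^{o(1)}$.

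To remove these factors we fill the loops of length at most $p^{1-c}$ by induction. The factor $p^{o(1)}$ is then paid only near the carpets of the larger loops, and we show that discounts placed there change LQG distances by a polynomially small fraction. So the bi-Lipschitz constant increases by a summable amount from one scale to the next. This step uses independence across annuli as in \cite{GMloc}, a tortuosity argument in the spirit of \cite{AB}, and mean porosity as in \cite{KR}.

\subsection{Outline}

Sections \ref{sec:maps} and \ref{sec:lqg} collect estimates for maps and for quantum disks. Section \ref{sec:joint} constructs the joint exploration, and Section \ref{sec:crude} deduces the comparison up to $p^{o(1)}$. Section \ref{sec:carpet} studies paths near carpets. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Boltzmann loop-decorated maps}\label{sec:maps}

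\subsection{Conventions}

We call $\map_k$ a \emph{disk} and write $|\map_k|$ for its number of vertices. Throughout, $p\to\infty$. Perimeters and scales are bounded by an arbitrary fixed power of $p$, and estimates are uniform in this range. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(p^{-A})$ for every $A$. We write $X\la Y$ if $X\le p^\eps Y$ w.o.p.\ for every $\eps>0$.

Such statements survive union bounds over polynomially many events, and conditioning on events of polynomial probability. The expected number of edges of $\map_k$ is $O(k^2)$ \cite[Sections 5.1 and 7.2]{Budd}. At a cost $O(p^{-A})$ we may therefore always assume that our maps have polynomial size.

\subsection{The peeling process}

We recall the process of \cite[Sections 2 and 3]{Budd}. An explored region has holes with simple and disjoint boundaries. Given the region, the holes are filled by independent disks. A hole of perimeter $0$ is an inner vertex. Put $w(k)=2g^{k+1}F^{(k)}$, with $F^{(0)}=1$. Peeling an edge of a hole of half-perimeter $P$ reveals a face of degree $2k$, reveals a loop of length $2k$, or glues the edge to another one. The respective probabilities are
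\begin{equation}\label{eq:peel}
g^{1-k}q_k\frac{w(P+k-1)}{w(P)},\qquad \frac n2 w(k)\frac{w(P+k-1)}{w(P)},\qquad \frac{w(k)}2\,\frac{w(P-k-1)}{w(P)} .
\end{equation}
The new holes have half-perimeter $P+k-1$ in the first case, $P+k-1$ and $k$ in the second, and $P-k-1$ and $k$ in the third. The measure given by $\nu(k-1)=g^{1-k}q_k+\frac n2w(k)$ and $\nu(-k-1)=w(k)$ is a probability measure. It is centred, because the associated walk oscillates and $\theta>1$.

By Chen's formula \cite[Appendix A.3]{Budd}, $w(k)=2g\int_{-1}^1x^{2k}\varrho(x)\,dx$ for an even function $\varrho$. Near $1$ it has the form $(1-x)^{1+b}A(x)+(1-x)^{2-b}B(x)$, with $A,B$ analytic and $A(1)>0$. Hence
\begin{equation}\label{eq:w}
w(k)=c_wk^{-1-\theta}\bigl(1+O(k^{-c_0})\bigr),\qquad c_0=\min(1-2b,\tfrac15),
\end{equation}
and $w(k)-w(k+1)=O(k^{-2-\theta})$.

We also use the following facts from \cite[Sections 4.3 and 5.1]{Budd}. In a disk with a marked vertex, the half-perimeter of the hole containing that vertex is a \emph{ricocheted walk} conditioned to be trapped at $0$. This walk has steps of law $\nu$. When it jumps to $-j<0$ it is moved to $j$ with probability $n/2$, which corresponds to entering a loop, and is trapped otherwise. Started from $k$, it is trapped at $0$ with probability $h(k)\asymp(1+k)^{-b}$. Moreover $f(k):=\expec|\map_k|=w(0)h(k)/w(k)$. The explicit generating function of $h$ is analytic off $[1,\infty)$ and is $O(|1-y|^{b-1})$ near $y=1$, so $h(k)-h(k+1)=O(k^{-1-b})$. Therefore
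\begin{equation}\label{eq:f}
f(k)\asymp(1+k)^2,\qquad |f(k+1)-f(k)|\le C(1+k).
\end{equation}

In the exploration \emph{truncated at level $X$} we peel, in any order, all holes of half-perimeter at most $X$, and freeze the others. Let $V$ be the final number of inner vertices and $N$ the number of frozen holes.

\begin{lemma}\label{lem:trunc}
There are $c_1,c_2>0$ such that, starting from holes of half-perimeters $k_i\le X$, the variable $Y=V/X^2+c_1N$ satisfies
\[
\expec Y\le X^{-2}\textstyle\sum_i f(k_i),\qquad \expec e^{c_2Y}\le\exp\bigl(c_2X^{-2}\sum_if(k_i)\bigr).
\]
Starting from one hole, $\expec N\le C(k/X)^{2+b}$. If moreover $X=Ck$ with $C$ a large constant, then $\prob(V\ge ck^2)\ge c$.
\end{lemma}

\begin{proof}
Choose $c_1$ with $f(k)\ge2c_1X^2$ for $k>X$. Give a hole the potential $f(k)$ if $k\le X$, and $c_1X^2$ otherwise. Let $\Delta$ be the change of the total potential when a hole of half-perimeter $P\le X$ is peeled, and let $\pi$ be the probability that this step freezes a hole. The sum of $f$ over all holes is a martingale, so $\expec\Delta\le-c_1X^2\pi$. Loops give $\pi\ge cP^{1+\theta}X^{-1-2\theta}$. By \eqref{eq:peel}--\eqref{eq:f}, the steps that freeze nothing contribute to $\expec\Delta^2$ at most
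\[
C\sum_{k\le P}k^{-1-\theta}(Pk)^2+C\sum_{P<k\le X}P^{1+\theta}k^{-2-2\theta}k^4\le CP^{1+\theta}X^{3-2\theta}\le CX^4\pi .
\]
Since $|\Delta|\le CX^2$, we get $\expec\Delta^2\le CX^4\pi$, and then $\expec e^{c_2\Delta/X^2}\le1$ for small $c_2$. This proves the two bounds on $Y$.

For one hole, the expected sum of $f$ over the frozen holes is $f(k)-\expec V$. This equals $f(k)$ times the probability that the conditioned walk exceeds $X$, which is at most $\sup_{j>X}h(j)/h(k)\le C(k/X)^b$. The bound on $\expec N$ follows. For $X=Ck$ we get $\expec V\ge f(k)/2$ and $\expec V^2\le C'k^4$, and we conclude by the Paley--Zygmund inequality.
\end{proof}

In the \emph{anchored} exploration each hole has a distinguished boundary vertex, its anchor, and we peel an edge at the vertex opposite to the anchor. The new hole containing the anchor keeps it. Any other new hole receives a new anchor.

\begin{lemma}\label{lem:anchor}
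W.o.p., for every vertex $v$ of a disk, the anchor changes at most $\log^2p$ times along the sequence of holes containing $v$. In particular $v$ is surrounded by at most $\log^2p$ loops.
\end{lemma}

\begin{proof}
The anchor changes only when the half-perimeter is at least halved or a loop is entered. For the unconditioned ricocheted walk at $P$, both require a step $\le-P/2$. Given such a step, the walk is trapped at a negative site with probability at least $c$, by \eqref{eq:w} and $n<2$. So the number of these steps has a geometric tail. Conditioning on being trapped at $0$, and summing over $v$, cost polynomial factors.
\end{proof}

The boundaries of consecutive holes containing $v$ meet or are joined by an edge. So if they all have diameter at most $\rho\ge1$ in some path metric, then $v$ is within distance $C\rho\log^2p$ of the boundary of the disk.

\subsection{Gaskets}

Let $\dg$ be the distance that uses only edges not crossed by loops. Its components are the \emph{gaskets}. Given its perimeter, a gasket is a critical Boltzmann map with large faces of index $\alpha=\theta+\frac12$ \cite{BBG,Budd}.

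\begin{lemma}\label{lem:gasket}
\begin{enumerate}[(i)]
\item Boundary vertices of a disk at most $x\ge1$ apart along the boundary are at $\dg$-distance $\la x^{1/2}$.
\item Every $\dg$-ball of radius $r\ge1$ in a disk has $\la r^{2\alpha}$ vertices.
\item With probability at least $c$, the outermost gasket of $\map_k$ has at least $ck^\alpha$ vertices and diameter at most $Ck^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A gasket of perimeter $2k$ has $\asymp k^\alpha$ vertices on average \cite{Budd16}. For (i) and (ii) we may therefore use the pointed law, which dominates the unpointed one up to a polynomial factor. By \cite{BDG} the pointed gasket is encoded by $k$ independent labelled mobiles. Their roots are the down-steps of a simple random walk bridge of length $2k$ along the boundary, and the labels are the distances to the marked vertex, up to a shift. By \cite[Theorem 1]{LGM}, the number of white vertices in $k$ mobiles is of order $k^\alpha$, and their labels are of order $k^{1/2}$, in the sense of tightness. This gives (iii) under the pointed law, on an event where the unpointed law has density bounded below.

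Tightness also shows that the labels in one mobile vary by more than $x^{1/2}$ with probability $O(1/x)$. So among $x$ consecutive mobiles, $\la1$ are exceptional in this sense, and the labels of the roots vary by $\la x^{1/2}$. The distance between two vertices is at most $2$ plus twice the oscillation of the labels on the contour interval between them. We use this bound between exceptional mobiles. We bypass each exceptional mobile along the boundary, where consecutive roots are $\la1$ apart. This proves (i).

For (ii), fix a value $j$ for the minimal label and reveal the white vertices in lexicographic order. A vertex of label at most $j+r$ has conditional probability at least $cr^{-2\alpha}$ to have a black child of degree of order $r^2$ around which the labels drop below $j$. So the probability that the minimum is $j$ and that $t$ vertices have label at most $j+r$ is at most $(1-cr^{-2\alpha})^t$. Sum over $j$, and then over all vertices and gaskets.
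\end{proof}

\subsection{Rerooting}

\begin{lemma}\label{lem:reroot}
Consider a property of a vertex that does not depend on the root and persists when the map is enlarged by gluing. If the root vertex of $\map_1$ has this property with probability $\pi$, then the probability that $\map_k$ has at most $p^C$ edges and contains such a vertex is at most $p^{C'}\pi$.
\end{lemma}

\begin{proof}
Closing the root face identifies $\map_1$ with a map on the sphere rooted at an uncrossed edge. Its weight does not depend on the root, and every vertex is incident to an uncrossed edge. Glue two disks of perimeter $2k$ to the two sides of a loop. This gives a map on the sphere, and the total weight of such maps is $ng^{2k}(F^{(k)})^2\asymp k^{-2-2\theta}$. Now move the root to the vertex in question.
\end{proof}

\section{Quantum disks}\label{sec:lqg}

\subsection{Metric and exploration}

The quantum disk $\disk_L$ of boundary length $L$ is obtained from $\disk_1$ by multiplying boundary lengths by $L$, areas by $L^2$ and distances by $L^s$. It is rooted at a typical boundary point, and moving the root by a fixed length preserves its law. The metric $D$ is local and conformally covariant \cite{GM,GMcov,Dev}. Hence the internal metric of a domain cut out by a curve is the LQG metric of the corresponding quantum surface. The metric extends continuously to the closed disk, where it induces the Euclidean topology \cite{HM}. We write $|P|$ for the $D$-length of a path.

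We draw an independent nested $\mathrm{CLE}_{\gamma^2}$ on the disk. The \emph{carpet} of a loop is the closed set of points on or inside it that are surrounded by none of its children. We regard the boundary of the disk as a loop. Given a starting point and a target on the boundary, the symmetric exploration of \cite{MSW} is a continuous curve in the outermost carpet which discovers the loops that it hits. Let $L_t$ and $R_t$ be the left and right boundary lengths, from the tip to the target, of the remaining domain.

\begin{theoremA}[{\cite[Section 1.2 and Proposition 5.1]{MSW}}]
On the event that the target is not reached by time $t$, the law of $(L,R)$ on $[0,t]$ has density
\[
\Bigl(\frac{L_0+R_0}{L_t+R_t}\Bigr)^{1+\theta}\mathbf 1_{\{L,R>0\text{ on }[0,t]\}}
\]
with respect to two independent centred $\theta$-stable processes with L\'evy measure proportional to $|x|^{-1-\theta}(\mathbf 1_{x<0}+\frac n2\mathbf 1_{x>0})\,dx$. The positive jumps are the lengths of the discovered loops. The negative jumps are the lengths of the domains that are cut off. Given $(L,R)$ up to a stopping time, the interiors of these loops, the cut-off domains and the remaining domain, each rooted at the tip, are independent quantum disks with independent CLEs.
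\end{theoremA}

Boundary lengths agree along arcs shared by two of these domains. The part of the original boundary swallowed on the left by time $t$ has length $L_0-\inf_{[0,t]}L$, and likewise on the right.

\subsection{Arcs and balls}

We use the description of $\disk_1$ in \cite{Cer}. In the half-plane $\HH$, with three typical boundary points at $0,1,\infty$, its field is $\phi=\phi^0+G+c$. Here $\phi^0$ is a free-boundary Gaussian free field (GFF). The function $G$ is a combination of $\log|z|$, $\log|z-1|$ and $\log(1\vee|z|)$, with singularities of strength $\gamma<Q=\frac2\gamma+\frac\gamma2$ at the three points. The random constant $c$ normalizes the boundary length, and the law is weighted by a negative power of the length before normalization. This weight has all moments. By H\"older's inequality we may ignore it when proving bounds $O(p^{-A})$ with $A$ arbitrary.

For $z\in\overline\HH$ and $r>0$, let
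\[
\sz(z,r)=\exp\bigl(\tfrac\gamma d\,(\phi_{r/2}(z+ir)+Q\log r)\bigr),
\]
where $\phi_{r/2}$ is the circle average. Let $\mathsf o(z,r)$ be a shortest loop around the annulus with centre $z+ir$ and radii $0.74r$ and $0.76r$. We need three standard facts.
\begin{enumerate}[(F1)]
\item The ratio $|\mathsf o(z,r)|/\sz(z,r)$ has all moments bounded, uniformly in $z$ and $r$ \cite[Proposition 3.1]{DFGPS}.
\item If $J\subset[0,1]$ has midpoint $z$, Euclidean length $r$ and quantum length $\mathsf b(J)$, the same holds for $\sz(z,r)/\mathsf b(J)^s$. This follows from scale invariance and the negative moments of multiplicative chaos.
\item For each $A$ there is $C$ such that the following holds with probability $1-O(\delta^A)$. Sets of spherical diameter at most $\delta^C$ have $D$-diameter and boundary length at most $\delta$, and $\sz(z,r)\le\delta$ for $r\le\delta^C$. This is H\"older continuity \cite{DFGPS,HM}.
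\end{enumerate}

\begin{lemma}\label{lem:cont}
In a quantum disk, all boundary arcs of length at most $x$ have diameter $\la x^s$, and all balls of radius $r$ have area $\la r^d$. Here $x,r\ge p^{-C}$.
\end{lemma}

\begin{proof}
By scaling we consider $\disk_1$. By symmetry between the three points we consider an arc $I\subset[0,1]$. Attach to a dyadic interval with midpoint $z$ and length $r$ the loop $\mathsf o(z,r)$. The loops of neighbouring intervals cross, and so do those of a parent and a child. The endpoints of $I$ are limits of a chain of such loops, attached to dyadic intervals contained in $I$, with at most four in each generation. By (F1) and (F2), w.o.p.\ every interval $J$ of generation $j$ has a loop of length at most $p^\eps2^{\eps j}\mathsf b(J)^s$. By (F3), except with probability $O(p^{-A})$, we have $\mathsf b(J)\le2^{-j/C}$ for all $j\ge C\log p$. Taking $\eps$ small and summing over $j$ gives the first claim.

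For the second, fix $\zeta>0$ and let $Y$ be the supremum of $\mathrm{area}(B)/r^{d-\zeta}$ over all balls $B$, where $r$ is the radius. The corresponding supremum over centres in a compact subset of the interior is finite by \cite[Theorem 1.1]{AFS}. The interior of a CLE loop is a quantum disk with compact closure in the ambient disk, and its internal balls are contained in ambient balls. So $Y<\infty$ almost surely.

With probability at least $\frac12$, the exploration discovers $c\delta^{-\theta}$ loops with length in $[\delta,2\delta]$. Their interiors are conditionally independent. For each of them the supremum is at most $Y$, and is distributed as a copy of $Y$ times a factor of order $\delta^{s\zeta}$. It follows that $\prob(Y>C\delta^{-s\zeta})\le C\delta^\theta$. Thus $Y$ has a tail exponent $\theta/(s\zeta)$, and the claim follows by taking $\zeta$ small.
\end{proof}

\section{A joint exploration}\label{sec:joint}

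Fix a scale $\ell$ that is a positive power of $p$, and put
\[
u=\exp\bigl((\log p)^{2/3}\bigr),\qquad \ell_*=\ell u^4,\qquad \Lambda=\ell^{1-c_0/2},\qquad c_*=c_0/6 .
\]
In this section discrete perimeters are counted in edges.

\subsection{Runs}

A \emph{run} in a hole starts from a boundary vertex, the tip, and has the opposite vertex as its target. At the times of a Poisson process of rate one, we peel one of the two edges at the tip, chosen at random. We continue in the hole containing the target. The tip stays in place unless it is cut off, in which case it moves to the other end of the peeled edge. Let $L$ and $R$ be the two boundary lengths from the tip to the target. A jump of size at least $\ell u$ is \emph{terminal} and ends the run. If there is none before time $\ell^\theta$, the run ends at that time and is \emph{complete}. The one or two holes left by the last step are the \emph{children} of the run. Each is rooted at the final position of the tip, its \emph{seam}.

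A run in a quantum disk is defined in the same way from Theorem A, with thresholds for terminal jumps that are specified in the next proof. We use primes for the continuum.

\begin{lemma}\label{lem:run}
Let the perimeters be $P\ge\ell u^3$ and $P'$, with $E=|P-P'|\le\ell$. There is a measure of total mass $1-O(p^{-A})$, for every $A$, on pairs of runs with the following properties. Its first marginal is at most the law of the discrete run. Its second marginal is at most $1+C(E+\Lambda)/\ell$ times the law of the continuum run. Almost everywhere:
\begin{enumerate}[(R1)]
\item before the terminal jump, $L,R,L',R'$ move by at most $\ell u^2$, and the displacements of $L,L'$ and of $R,R'$ differ by at most $\Lambda$;
\item both runs are complete, or their terminal jumps have the same side and sign; the perimeters of corresponding children differ by at most $E+C\Lambda$, and by at most $C\Lambda$ for the interior of a loop;
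\item the sum of $f$ over the discrete holes left behind before the terminal jump is at most $\ell^2u^3$;
\item if the runs are complete, each has at least $u$ negative jumps with size in $[\ell/u,2\ell/u]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call \emph{free} the process with independent steps obtained from \eqref{eq:peel} by dropping the ratio of $w$'s and the requirement that a gluing fits between tip and target. The law of a run is the free law, restricted to the event that all steps fit, and weighted by the final value of $w$ over its initial value. The free walk is symmetric in the two sides and $\nu$ is centred, so $L$ and $R$ are centred.

There are four kinds of jumps, according to side and sign. By \eqref{eq:w}, each has a jump measure with tail $cx^{-\theta}(1+O(x^{-c_0}))$, and the ratio of the positive to the negative constant is $n/2$. We scale time in Theorem A so that the constants agree. Let $\psi$ be the increasing map that pushes the L\'evy measure, restricted to a suitable $[x_0,\infty)$, to the discrete jump measure. Then $|\psi(x)-x|\le Cx^{1-c_0}$. We generate the free walk from the jumps of the stable processes through $\psi$, and call a continuum jump terminal if its image is.

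The difference of the two processes is a centred L\'evy process. Without the terminal jumps it has jumps $O((\ell u)^{1-c_0})$, variance rate $O((\ell u)^{2-2c_0-\theta})$ and drift $O((\ell u)^{1-c_0-\theta})$. Bernstein's inequality shows that it stays below $\Lambda$ up to time $\ell^\theta$ w.o.p. The same inequality gives the rest of (R1) and (R3). The jumps in (R4) occur at a rate of order $u^\theta\ell^{-\theta}$, so (R4) holds w.o.p.\ as well.

Given the past and its kind, the terminal jump is drawn on each side from the jump measure above a threshold. The two thresholds differ by at most $\Lambda$. We now recouple these two sizes. Spread the discrete size $J$ uniformly over $[J,J+2]$. For a positive jump, translate the result so that the thresholds match. For a negative jump, apply the affine map from the range of sizes that fit on the discrete side to the range that fits in the continuum. Its slope is $1+O((E+\Lambda)/\ell)$. This gives (R2).

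Finally, restrict to the event (R1)--(R4) and weight by the discrete density. This density is polynomially bounded, so the lost mass is negligible. The child containing the target has perimeter at least $P/3$. By \eqref{eq:w}, the discrete density and the density of the terminal jump agree with their continuum counterparts up to a factor $1+O((E+\Lambda)/\ell)$.
\end{proof}

\subsection{Rounds}

A \emph{round} starts with a run from a boundary vertex of a hole of perimeter at least $\ell_*$. After a terminal jump we start a new run from the seam of the larger child. The round ends with the first complete run. The child in which the round continues, and the children of perimeter at least $\ell_*$, are kept \emph{open}. All other holes are \emph{filled}, that is, revealed entirely.

A run ends with a terminal jump with probability $O(u^{-\theta})$. So w.o.p.\ a round has at most $\frac12\log u$ runs, and all of them start in holes of perimeter at least $\ell u^3$.

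Start from a disk and a quantum disk of the same perimeter. Perform at most $\ell^{c_*}$ rounds, choosing the starting points by any rule that depends only on the explored part of the discrete map. On the continuum side we copy these choices. Here the point at distance $x$ from the root of a discrete hole of perimeter $P$ has as its \emph{partner} the point at distance $xP'/P$ in the corresponding continuum hole. We round to the nearest vertex when necessary.

Applying Lemma \ref{lem:run} to each run gives a measure $\QQ$. After $N'$ runs the perimeters differ by at most $CN'\Lambda$. By (R1) and (R2), each run shifts the position of a surviving boundary point, relative to its partner, by at most $CN'\Lambda$. Since $N'\le\ell^{c_*}\log u$, we have $CN'^2\Lambda\le\frac12\ell^{1-c_0/7}$. Therefore:
\begin{enumerate}[(Q1)]
\item $\QQ$ has mass $1-O(p^{-A})$ for every $A$, and its discrete marginal is at most the true law;
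\item $\QQ\le(1+\ell^{-c_0/7})\,\QQ'$, where under $\QQ'$ the continuum side is a quantum disk with its CLE, explored by a Markovian rule with auxiliary randomness;
\item the accumulated shift of any surviving boundary point is at most $\ell$.
\end{enumerate}
To define $\QQ'$, sample each continuum run from its true law, and then the discrete run from its conditional law under the measure of Lemma \ref{lem:run}.

So whatever holds w.o.p.\ for one of the two explorations holds under $\QQ$, up to negligible mass. Moreover $\QQ/(1+\ell^{-c_0/7})$ can be completed to a genuine coupling of the two surfaces, by adding a mass $O(\ell^{-c_0/7})$.

\subsection{Transfer of paths}

The following definitions are made on each side separately. A \emph{marked point} is a point on the boundary of the initial disk or of an open child, together with this hole.

Consider run $i$, in a hole $H$. A point of $\partial H$ is \emph{far} if it is more than $2\ell_*$ away, along $\partial H$, from the starting point and from the landing point of a negative terminal jump. The landing point is taken to be at distance $J$ from the starting point, on the side of the jump. A point on either side of a terminal loop is far if it is more than $2\ell_*$ away, along the loop, from the seam. By (R1), a far point is not touched by the run and lies on the boundary of an open child. Far points that face each other across the terminal loop are \emph{twins}.

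Let $Z_i$ be the set of the other boundary points of $H$ and of its open children. It is a union of at most four arcs of length $O(\ell_*)$. The \emph{cell} $C_i$ is what remains of the closure of $H$ after removing the open children and the far points. A \emph{thread} is a class of marked points under the following two relations: a far point is related to the same point in the child, and twins are related.

Suppose that the discrete map carries a path metric, and let $\rho$ be a unit of length. Consider the following conditions.
\begin{enumerate}[(A)]
\item At any step, arcs of length $O(\ell_*)$ on the boundary of a hole have diameter $\la\rho$.
\item Any path of length at most $\rho$ meets $\la1$ of the sets $Z_i$.
\end{enumerate}
Under (A), each $Z_i$ has diameter $\la\rho$. Indeed its arcs, together with the arcs around the seams of the filled children, form a connected set, up to one edge between the two seams. For the same reason, all the sets $Z_i$ of one round, and the tip at any given step of the round, are within distance $\la\rho$ of each other.

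In the continuum, (A) and (B) hold with $\rho=\ell^s$. Condition (A), at the ends of runs and at the jumps in (R4), follows from Lemma \ref{lem:cont}. By (R4) and independence, w.o.p.\ every round cuts off a quantum disk that has area at least $c(\ell/u)^2$ within distance $\ell^s$ of its root. These disks are disjoint. So Lemma \ref{lem:cont} gives (B), and more generally
\begin{equation}\label{eq:pack}
\text{a ball of radius }(K\ell)^s\text{ meets }\la K^2\text{ of the sets }Z_i\qquad(K\ge1).
\end{equation}

\begin{lemma}\label{lem:transfer}
Assume (A) and (B) on the discrete side. Measure distances in units of $\rho$ on the discrete side and of $\ell^s$ in the continuum. Suppose that two marked points are joined, on either side, by a path of length at most $K$ in the explored part, which meets the remaining open holes at most at its ends. Then their partners are at distance $\la K+1$.
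\end{lemma}

\begin{proof}
The partners of the points of $Z_i$ lie in arcs of length $O(\ell_*)$ around the corresponding starting point, landing point and seams. They form a set of diameter $\la1$.

Next, two points on the same thread have partners at distance $\la1$. To see this, follow the partner of a far point through the next runs. By (Q3) it stays within boundary distance $\ell$ of the partner of the current point of the thread. So it is not touched by these runs and passes to the corresponding children. Likewise, the partners of two twins are within $C\ell$ of being twins. Now apply (A).

By induction on the number of runs, the continuum side has the following properties.
\begin{itemize}
\item The cells and the closures of the remaining open holes are closed sets that cover the disk. (A far point has a neighbourhood consisting of far points and points of open children.)
\item A point of $C_i$ that lies in another of these sets, or carries a marked point, is in $Z_i$.
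\item Two marked points at the same location are connected by threads and by sets $Z_i$ containing that location.
\end{itemize}
The same holds in the explored discrete map, except that twins are joined by an edge instead of being at the same location.

Follow the path, always jumping to its last visit to the current cell. This connects the two marked points by a chain of threads and of distinct sets $Z_i$ that meet the path. By (B) the chain has $\la K+1$ links, and the partners of the two ends of a link are at distance $\la1$.
\end{proof}

\section{Distances up to subpolynomial factors}\label{sec:crude}

\subsection{Induction on the scale}

\begin{proposition}\label{prop:crude}
Let $x\ge1$. In a disk, boundary vertices at most $x$ apart along the boundary are at graph distance $\la x^s$, and all balls of radius $x^s$ have $\la x^2$ vertices. Conditions (A) and (B) hold for $\dgr$ with $\rho=\ell^s$.
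\end{proposition}

The induction needs a first scale at which (A) and (B) are known. We create one by changing the metric. Fix a small $\sigma>0$ and let $\ell_0=p^\sigma$. Define $d_*$ by allowing, as a single step, either one edge or a path of at most $\ell_0^{1/2}$ uncrossed edges. Then
\begin{equation}\label{eq:star}
d_*\le\dgr\le\ell_0^{1/2}d_* .
\end{equation}
Put $\rho(\ell)=(\ell/\ell_0)^s$, and consider two statements about all disks.
\begin{itemize}
\item[$\mathrm U(\ell)$:] Boundary vertices at most $\ell$ apart along the boundary are at $d_*$-distance $\la\rho(\ell)$.
\item[$\mathrm V(\ell)$:] All $d_*$-balls of radius $\rho(\ell)$ have $\la\ell^2$ vertices.
\end{itemize}
Call $\ell\ge\ell_0$ \emph{regular} if $\mathrm U(\ell)$ holds, and either $\ell=\ell_0$ or $\mathrm V(\ell p^\eps)$ holds for all small $\eps>0$. By Lemma \ref{lem:gasket}(i), $\ell_0$ is regular.

\begin{lemma}\label{lem:AB}
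If $\ell$ is regular, then (A) and (B) hold for $d_*$ with $\rho=\rho(\ell)$.
\end{lemma}

\begin{proof}
Condition (A) follows from $\mathrm U(\ell)$, since each hole is filled by a disk.

Let $\ell>\ell_0$. By Lemmas \ref{lem:trunc} and \ref{lem:anchor} and $\mathrm U(\ell)$, a hole as in (R4) has, with probability at least $c$, at least $c(\ell/u)^2$ vertices within distance $\la\rho$ of its boundary. So w.o.p.\ every round owns that many vertices within distance $\la\rho$ of its sets $Z_i$. The fillings of distinct holes have disjoint vertex sets, so (B) follows from $\mathrm V(\ell p^\eps)$.

Let $\ell=\ell_0$. It suffices to consider a path of at most $\ell_0^{1/2}$ edges in one gasket. Apart from the run that discovered the loop bounding this gasket, a run whose set $Z_i$ meets the path takes place in this gasket. So does the rest of its round, because the outer child of a loop is the larger one. By Lemma \ref{lem:gasket}(i) and (iii), the round owns $c(\ell/u)^\alpha$ vertices within $\dg$-distance $\la\ell^{1/2}$ of the path. Now apply Lemma \ref{lem:gasket}(ii).
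\end{proof}

\begin{lemma}\label{lem:step}
If $\ell$ is regular and $K=\ell^c$ with $0<c<c_*/3$, then $\mathrm U(K\ell)$ and $\mathrm V(K\ell)$ hold.
\end{lemma}

\begin{proof}
Write $\rho=\rho(\ell)$, so that $\rho(K\ell)=K^s\rho$.

\emph{Step 1: exploring a neighbourhood.} Let $I$ be a boundary arc of length at most $jK\ell$ in a disk of perimeter at least $\ell_*$. Start each round at a vertex of an open hole that is $d_*$-closest to $I$. We claim that after $N=\lceil jK^2p^\eps\rceil\le\ell^{c_*}$ rounds, w.o.p.\ no open hole is within distance $K^s\rho$ of $I$. Otherwise each of the $N$ starting points was joined to $I$ by a path of length at most $K^s\rho$ in the part explored before its round. By Lemma \ref{lem:transfer}, their partners are within distance $\la(K\ell)^s$ of the partner of $I$. This arc is a union of $j$ arcs of diameter $\la(K\ell)^s$. So \eqref{eq:pack} gives $N\la jK^2$, a contradiction.

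The claim also holds for a disk of any perimeter $P$ that is conditioned so that a first peeling step, at an edge of $I$, reveals a given loop of length $J\ge\ell_*$. Treat this step as the first run. Pair it with a quantum disk of perimeter $P\vee\Lambda$, conditioned on the following event. Its first jump larger than $1$ occurs before time $1$, before $L'$ or $R'$ has moved by $1$, and is a loop on the same side with length in $[J,J+1]$. Both conditionings have polynomial probability, and the perimeters of the children differ by $O(\Lambda)$. So nothing else changes.

\emph{Step 2: proof of $\mathrm U(K\ell)$.} If the perimeter is less than $\ell_*$, use $\mathrm U(\ell)$. Otherwise let $v,v'$ be the two vertices, and apply Step 1 with $I=\{v\}$ and $Kp^\eps$ in place of $K$. A geodesic between the partners of $v$ and $v'$ has length $\la(K\ell)^s$. If it met an open hole, Lemma \ref{lem:transfer} would give an open hole within distance $\la K^s\rho$ of $v$, contrary to Step 1. So the lemma applies to the whole geodesic, and $d_*(v,v')\la K^s\rho$.

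\emph{Step 3: proof of $\mathrm V(K\ell)$.} The difficulty is that a filled hole can be very large inside. Let $X=K\ell p^\eta$ with $\eta>0$ small. A \emph{seed} is either a disk of half-perimeter in $(X,2X]$, or a disk of half-perimeter at most $X$ conditioned so that the first step reveals a given loop of half-length more than $X$. In an exploration truncated at level $X$, each step that freezes a hole produces one seed. Let $F$ be the number of vertices within distance $K^s\rho$ of the boundary, and let $\Phi(t)$ be the supremum of $\prob(F>t)$ over seeds of polynomial size.

Apply Step 1 to a seed, with $I$ the whole boundary, $j=4p^\eta$ and $N=K^2p^{3\eta/2}$. W.o.p.\ all vertices counted by $F$ lie in filled holes. By (R3), the sum of $f$ over these holes is at most $N\ell^2u^9\le X^2p^{-\eta/3}$. When filling each of them, first perform the exploration truncated at level $X$. By Lemma \ref{lem:trunc}, applied to the holes in succession, this produces $\la X^2$ inner vertices in total. It also produces a number of new seeds that is $\la1$ and has mean $O(p^{-\eta/3})$. Any other vertex counted by $F$ lies in a new seed, within distance $K^s\rho$ of its boundary. A union bound over the new seeds gives, for all $\eps$ and $A$,
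\[
\Phi\bigl(p^\eps(X^2+t)\bigr)\le Cp^{-\eta/3}\,\Phi(t)+O(p^{-A}).
\]
Iterating a bounded number of times shows that $F\la X^2$ for every seed. One more truncated exploration gives the same bound for $\map_1$. Since $\eta$ is arbitrary, Lemma \ref{lem:reroot} gives $\mathrm V(K\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crude}]
By Lemma \ref{lem:step}, if $\ell$ is regular then so is $\ell^{1+c}$ for $0<c<c_*/3$. After finitely many steps we obtain $\mathrm U$ and $\mathrm V$ at any fixed power of $p$ beyond $\ell_0$. By \eqref{eq:star} the two estimates hold for $\dgr$ up to factors $p^{O(\sigma)}$, and $\sigma$ is arbitrary. Conditions (A) and (B) follow as in Lemma \ref{lem:AB}.
\end{proof}

\subsection{Corollaries}

An exploration by rounds is \emph{exhaustive} if it continues until no open hole is left. Put $\chi=c_*/10$.

\begin{lemma}\label{lem:exh}
\begin{enumerate}[(i)]
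\item Let $\ell\ge p^{1-\chi}$. Except with probability $O(p^{-(2+b)\chi})$, an exhaustive exploration of $\map_p$ has $\la p^{2+2\chi}/\ell^2$ runs. In particular Section \ref{sec:joint} applies to it.
\item Suppose that an exploration of $\map_p$ produces disjoint holes of half-perimeter at most $p^{1-\eps}$. Then there is $\eps'>0$ such that, with probability tending to one, all their fillings have diameter at most $p^{s-\eps'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:trunc} with $X=p^{1+\chi}$. Except with the stated probability nothing is frozen, and then $|\map_p|\la X^2$. Each round owns at least $c(\ell/u)^2$ vertices. This proves (i).

For (ii), explore the holes by the anchored exploration truncated at $X=p^{1-\zeta}$. Since $\expec\sum_if(k_i)\le f(p)$, the expected number of frozen holes is at most $C(p^{1-\eps}/X)^bp^2/X^2$. This tends to $0$ for small $\zeta$. If nothing is frozen, all diameters are $\la X^s$ by Lemma \ref{lem:anchor} and Proposition \ref{prop:crude}.
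\end{proof}

There is a continuum analogue of (ii). In the unit disk, a cell or a hole lies in the convex hull of its topological boundary, and the boundary of $C_i$ is contained in $Z_i$. Since $D$ induces the Euclidean topology, we obtain:
\begin{equation}\label{eq:small}
\begin{gathered}
\text{in $\disk_{2p}$, cells at scale $\ell\le p^{1-\eps}$ and holes of perimeter at most $p^{1-\eps}$}\\
\text{have diameter $o(p^s)$, uniformly, in probability.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:arms}
Let $x<m$ be two fixed positive powers of $p$. For each $A$ there is $j_0$ such that, with probability $1-O(p^{-A})$, no ball of radius $x^s$ in $\map_p$ touches more than $j_0$ loops of half-length at least $m$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reroot} we may consider the ball around the root of $\map_1$. Peel all edges with an endpoint in this ball. This discovers exactly the loops that touch it.

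W.o.p.\ a loop of half-length in $[x,2x]$ contains $x^2p^{-o(1)}$ vertices within distance $\la x^s$ of each of its points, as one round at scale $x/u^4$ shows. A vertex lies inside at most $\log^2p$ loops. By Proposition \ref{prop:crude}, we therefore discover $\la1$ loops of this size. Hence the sum, over all steps, of the conditional probabilities of discovering such a loop is also $\la1$. By \eqref{eq:peel} and \eqref{eq:w}, at each step the probability of discovering a loop of half-length at least $m$ is smaller by a factor $C(x/m)^\theta$. So the probability of discovering $j_0$ of these is at most $(x/m)^{j_0}$, up to a negligible term.
\end{proof}

\section{Paths near the carpets}\label{sec:carpet}

Consider a finite family of CLE loops in $\disk_1$ that contains the boundary and, with each loop, its ancestors. We call the union of their carpets a \emph{skeleton}. The aim of this section is the following result.

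\begin{proposition}\label{prop:remove}
Given $A$, $j_0$ and $0<\beta_1<\beta_2$, there is $\eps>0$ such that the following holds with probability $1-O(p^{-A})$. Let $S$ be the skeleton of any family such that every ball of radius $p^{-\beta_1}$ meets at most $j_0$ of its loops. Let $\mathcal N$ be the set of points within distance $p^{-\beta_2}$ of $S$. Then every path $P$, with endpoints $x$ and $y$, satisfies
\[
D(x,y)\le(1+p^{-\eps})\,|P\setminus\mathcal N|+p^{-\eps}|P|+p^{-\beta_1}.
\]
\end{proposition}

Here $|P\setminus\mathcal N|$ is the length that $P$ spends outside $\mathcal N$.

\subsection{Carpets contain no rectifiable path}

\begin{lemma}\label{lem:unrect}
Almost surely, the outermost carpet of $\disk_1$ contains no non-constant path of finite $D$-length.
\end{lemma}

\begin{proof}
Suppose that with probability at least $\eta$ it contains a path of length at most $1/\eta$ whose endpoints are at distance at least $\eta$. Rescale to $\disk_{2p}$ and couple with $\map_p$ by an exhaustive exploration at scale $\ell=p^{1-\chi}$. The carpet is covered by the cells of the runs that take place in the outermost gasket. By \eqref{eq:small}, the path contains two marked points of these runs at distance at least $cp^s$. Let $v,v'$ be their partners.

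The proof of Lemma \ref{lem:transfer} connects them by a chain of $\la(p/\ell)^s$ links. This chain uses no twins and no inner side of a loop. By Lemma \ref{lem:gasket}(i),
\[
\dg(v,v')\la(p/\ell)^s\ell^{1/2}=x^{1/2},\qquad\text{where } x=p^{1-\chi(1-2s)}.
\]
Since $s<\frac12$, the scale $x$ is polynomially smaller than $p$.

Perform a second exhaustive exploration of $\map_p$, at scale $x$. By Lemma \ref{lem:AB} with $\ell_0=x$, the gasket path from $v$ to $v'$ meets $\la1$ of its sets $Z_i$. Each has graph diameter $\la x^s$, and the filled holes are small by Lemma \ref{lem:exh}(ii). So $\dgr(v,v')\le p^{s-\eps}$ for some $\eps>0$, with probability tending to one. Applying Lemma \ref{lem:transfer} to the first exploration, the two marked points are at distance $\la p^{s-\eps}$. This is a contradiction.
\end{proof}

\subsection{Good annuli}

We generate the nested CLE from a single Brownian loop soup in $\HH$. The first generation consists of the outer boundaries of the outermost clusters \cite{SW}. The soup loops inside such a boundary that do not touch it form a new soup \cite[Theorem 1]{QW}, and we iterate. Let $U$ be an open disk in $\HH$, or a half-disk together with its diameter on $\R$. Let $\Upsilon_U$ be the carpet generated by the soup loops contained in $U$. By Lemma \ref{lem:unrect} and local absolute continuity, almost surely $\Upsilon_U\cap U$ contains no non-constant rectifiable path.

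An \emph{annulus} has a centre $z$ and a radius $r$, with $z\in\R$ or $\operatorname{Im}z\ge10r$. It \emph{surrounds} the points within $r/4$ of $z$. Write $A(a,a')=\{y\in\overline\HH: ar\le|y-z|\le a'r\}$ and $A^+=A(\frac12,5)$. Let $\ar$ be the least length of a path in $A(3,4)$ that separates its two boundary circles in $\overline\HH$.

A subset of $A^+$ is \emph{sparse} if it is a union of closed sets $S_1,\dots,S_{j_0+1}$ with the following property. For every $U\subset A^+$ in a fixed countable basis, if $\overline U$ is disjoint from $S_1\cup\dots\cup S_{i-1}$, then $S_i\cap U\subset\Upsilon_U$. If $A^+$ meets at most $j_0$ loops of the family defining a skeleton $S$, then $S\cap A^+$ is sparse. To see this, list the carpets that meet $A^+$ by generation. Each loop lies in the carpet of its parent, and away from a loop its carpet is contained in the local carpets.

We use independence across scales in the following form. Take $n$ annuli with radii $32^{-i}r$ surrounding a given point. Suppose that each carries an event of probability at least $1-\eta$, determined by the GFF modulo constants and the soup loops in $A(\frac14,6)$. Then:
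\begin{equation}\label{eq:indep}
\text{at least half of the events occur, except with probability }Ce^{-A'n},
\end{equation}
where $A'$ is as large as we like if $\eta$ is small. For the whole-plane GFF this is \cite[Lemma 3.1]{GMloc}, and the soup is exactly independent across disjoint annuli. For centres on $\R$ one writes the free-boundary field as the even part of a whole-plane field. For the other centres one uses local absolute continuity. At most two of the radii admit neither kind of centre, and we discard them.

\begin{lemma}\label{lem:good}
For each small $\eta>0$ there are constants $K,K_1,K_2$ and a notion of \emph{good} annulus, of probability at least $1-\eta$ and determined as above, such that a good annulus has the following properties.
\begin{enumerate}[(G1)]
\item A path that crosses $A(1.2,1.8)$ and stays within Euclidean distance $r/K$ of a sparse set has length at least $2\ar$.
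\item A path in $A^+$ of Euclidean diameter at least $r/K_1$ has length at least $\ar/K_2$. The set $A^+$ has $D$-diameter at most $K_2\ar$. The ratio $\ar/\sz(z,r)$ lies in $[1/K_2,K_2]$.
\item Every point of $A(1,2)$ is surrounded by a good annulus with radius in $[r/K_1,r/100K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A sparse set contains no non-constant rectifiable path. Indeed, let $i$ be minimal such that a non-constant piece of the path lies in $S_1\cup\dots\cup S_i$. Then a smaller piece lies in $S_i\cap U$ for some $U$ as in the definition, and hence in $\Upsilon_U$.

Hausdorff limits of sparse sets are sparse. By compactness and lower semicontinuity of length, almost surely (G1) holds for large $K$. By scale invariance and local absolute continuity, we can choose $K$ so that it holds with probability at least $1-\eta/4$ for every annulus. Given $K_1$, the same is true of (G2) for large $K_2$, where the diameter is measured with paths in $A(\frac14,6)$.

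Call an annulus $0$-good if (G1) and (G2) hold. Call it $(k+1)$-good if it is $0$-good and (G3) holds with $k$-good annuli, chosen from a fixed grid of centres and from the $n$ radii $32^{-i}r/100K$. Suppose that $k$-good annuli have probability at least $1-\eta$. By \eqref{eq:indep} with $A'=10$, the last condition fails with probability at most $CK^232^{2n}e^{-10n}$. This is less than $\eta/2$ for a suitable $n$, which depends on $K$ and $\eta$ but not on $k$ and fixes $K_1$. So all $k$-good events have probability at least $1-\eta$. They decrease with $k$, and we define goodness as their intersection.
\end{proof}

We define goodness with the GFF $\phi^0$, but we use it for $\phi$. For all but a bounded number of the radii around a given point, $G$ has oscillation at most a constant $C$ on $A(\frac14,6)$. Replacing the $2$ in (G1) by $2e^{C}$ in the definition, and increasing $K_2$, we obtain (G1)--(G3) for $\phi$ at these radii.

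\subsection{Proof of Proposition \ref{prop:remove}}

Put $\beta=(\beta_2-\beta_1)/4$, $t=p^{-\beta_2}$ and $\omega=p^{-\eps}$. Define the discounted length
\[
|P|_\omega=|P\setminus\mathcal N|+\omega|P\cap\mathcal N| .
\]

\emph{Step 1: many good annuli around each point.} By (F3) we can choose $C$ so that sets of spherical diameter $p^{-C}$ have $D$-diameter at most $t$. We may then restrict to points $z$ with $|z|\le p^C$ in a grid of mesh $p^{-3C}$. Let $r_z$ be the smallest dyadic radius in $[p^{-2C},p^{2C}]$ with $\sz(z,r_z)\ge p^{-\beta_1-\beta}$. By (F3), $r_z\ge p^{-C}$.

The loops $\mathsf o(z,r)$ with $r<r_z$ form a connected chain. By (F1), $z$ is within distance $\la p^{-\beta_1-\beta}$ of each of them. If $r_z$ does not exist, then $z$ is within this distance of $\infty$.

The increments of $\log\sz(z,\cdot)$ over $n$ dyadic scales are Gaussian, with mean and variance $O(n)$. So if $\beta'$ is small, then $\sz(z,32^{-i}r_z)\ge p^{-\beta_1-2\beta}$ for all $z$ and all $i\le\beta'\log p$, except with probability $O(p^{-A})$. Now choose $\eta$ small in \eqref{eq:indep}. Except with probability $O(p^{-A})$, every point for which $r_z$ exists has a \emph{list} of at least $c\log p$ good annuli surrounding it. Their regions $A^+$ are disjoint, they are within distance $\la p^{-\beta_1-\beta}$ of the point, and
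\[
tp^{\beta}\le\ar\la p^{-\beta_1-\beta}.
\]
By (G2) and the assumption on the family, $S$ is sparse in each of them.

\emph{Step 2: a lower bound for crossings.} Consider a good annulus in which $S$ is sparse and $\ar>K_2t$, and a path that crosses $A(1,2)$ and stays in it. Say that the crossing has a \emph{gap} if one of its points is at Euclidean distance at least $r/2K$ from $S$. By (G2), the crossing then contains a piece of length at least $\ar/K_2$ that is outside $\mathcal N$.

If there is no gap, cut the crossing into consecutive pieces as follows. At the current point choose a good annulus as in (G3), of radius $r'$, and follow the path until it is at distance $2r'$ from the centre. Stop once the current point is beyond radius $1.9r$. Each piece contains a crossing of its annulus, and is enclosed by the separating path of that annulus, whose length $\ar'$ is at least $\ar/K_2$ by (G2). The separating paths that are not enclosed by other ones form a connected set. This set crosses $A(1.2,1.8)$ within Euclidean distance $r/K$ of $S$. By (G1),
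\begin{equation}\label{eq:double}
\textstyle\sum\ar'\ge2\ar .
\end{equation}

By induction on $k$, if $\ar>K_2^{k+1}t$ then every crossing has discounted length at least $\min(1,2^k\omega)\,\ar/K_2$. Fix $i$ with $2^i>K_2$. Take $\eps$ so small that $K_2^{k+i+1}<p^\beta$ for some $k$ with $2^k\omega\ge1$. Then for an annulus in a list, \eqref{eq:double} gives the following alternative. Either a crossing has discounted length at least $2^i\ar/K_2>\ar$, or a gap appears within the first $i$ generations of the subdivision. In the second case it contains a piece outside $\mathcal N$ of length at least $c\,\ar$, where $c=K_2^{-i-1}$.

\emph{Step 3: porosity.} Let $P$ minimize the discounted length among the paths from $x$ to $y$. It exists because $\mathcal N$ is closed. Parametrize it on $[0,T]$ by discounted length, so that $|\tau-\tau'|\le D(P(\tau),P(\tau'))$.

Call a time $\tau$ \emph{exceptional} if $P(\tau)$ has no list, or if an annulus of its list has $x$ or $y$ within $4r$ of its centre. The points without a list form a set of diameter $\la p^{-\beta_1-\beta}$. Two annuli of the same radius $r$ whose centres are within $4r$ of $x$ have overlapping regions $A^+$. So for each of the $O(\log p)$ radii, and each endpoint, the points of the second kind also form a set of diameter $\la p^{-\beta_1-\beta}$. Hence the exceptional times have measure $\la p^{-\beta_1-\beta}$.

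Let $E$ be the set of other times at which $P$ is in $\mathcal N$, and let $\tau\in E$. For each annulus in the list of $P(\tau)$, the path meets the separating path both before and after $\tau$. By minimality, the time between these two meetings is at most $\ar$. By Step 2, there is an interval of length at least $c\,\ar$, within distance $\ar$ of $\tau$, during which $P$ is in $A^+\setminus\mathcal N$. These intervals are disjoint for different annuli. So only a bounded number of annuli have $\ar$ in a given dyadic range, and the list gives at least $c'\log p$ distinct dyadic values of $\ar$.

Take two dyadic grids on the time axis, shifted by one third, so that every interval lies in a grid interval at most six times as long. For each $\tau\in E$, in one of the two grids, at least $c''\log p$ of the intervals containing $\tau$ have a descendant disjoint from $E$, a bounded number of generations down. A uniform point avoids such a descendant with conditional probability bounded away from one. Hence $E$ has measure at most $p^{-\eps_0}(T+p^{-\beta_1})$, where $\eps_0>0$ does not depend on $\eps$.

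Take $\eps<\min(\eps_0,\beta)/3$. Then
\[
D(x,y)\le|P|\le T+\omega^{-1}\bigl(\text{time spent in }\mathcal N\bigr)\le(1+p^{-\eps})\,T+p^{-\beta_1}.
\]
Since $T$ is at most the discounted length of any path from $x$ to $y$, the proposition follows after decreasing $\eps$.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $\tau=b\chi/20$ and $a=2\chi+10\tau$, so that $a<(2+b)\chi$. Identify the boundaries of $\map_k$ and $\disk_{2k}$ by length from the root. Let $\kappa(k)$ be the infimum of the $\kappa\ge1$ for which there is a coupling such that, with probability at least $1-k^{-a}$,
\begin{equation}\label{eq:H}
\dgr\le\kappa D+k^{s(1-\tau/2)}\quad\text{and}\quad D\le\kappa\,\dgr+k^{s(1-\tau/2)}
\end{equation}
for all pairs of boundary points. Put
\[
m=p^{1-\tau},\qquad \ell=m^{1-\tau/2},\qquad R=p^{s(1-1.1\tau)},\qquad t=p^{s(1-1.3\tau)} .
\]
Each of $\ell^s$, $t$, $R$, $m^s$, $p^{s(1-\tau/2)}$ is polynomially smaller than the next.

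Apply Lemma \ref{lem:transfer} to an exhaustive exploration at scale $\ell$. By Lemma \ref{lem:exh}(i) and (Q2), the probability of failure is $o(p^{-a})$. This shows that
\begin{equation}\label{eq:apriori}
\kappa(p)\le p^{o(1)} .
\end{equation}

\begin{proposition}\label{prop:renorm}
There is $\eps>0$ such that $\kappa(p)\le p^{-\eps}+\max_{\ell\le k\le m}\kappa(k)$ for large $p$. In the coupling that gives this bound, \eqref{eq:H} holds for all pairs of marked points of an exploration at scale $\ell$. Each hole left by this exploration has half-perimeter at most $m$.
\end{proposition}

\begin{proof}
Let $\kappa=p^{-1}+\max_{\ell\le k\le m}\kappa(k)$, which is $p^{o(1)}$ by \eqref{eq:apriori}. We write $\eps$ for positive exponents that may decrease from line to line.

\emph{The coupling.} Explore $\map_p$ and $\disk_{2p}$ jointly at scale $\ell$. An open hole that is the interior of a terminal loop of half-length at most $m$ is \emph{selected}. We never start a round in a selected hole, and we continue until no other open hole is left.

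Fill each pair of selected holes, independently, with a coupling for which \eqref{eq:H} holds with the constant $\kappa$. The continuum filling has to be rescaled by a factor $1+O(\Lambda/\ell)$, by (R2). Call the pair \emph{bad} if \eqref{eq:H} fails in it. In the other pairs the internal distances between boundary points satisfy
\begin{equation}\label{eq:hole}
\dgr\le(\kappa+p^{-\eps})D+\ell^s\quad\text{and}\quad D\le(\kappa+p^{-\eps})\dgr+2\ell^s .
\end{equation}
By Lemma \ref{lem:exh}(i) there are $\la p^{2\chi+3\tau}$ selected holes. Each is bad with probability at most $\ell^{-a}\le p^{-a+\tau}$. So there is a constant $j$ such that at most $j$ are bad, except with probability $o(p^{-a})$.

\emph{The skeleton.} Let $S$ be the union of the outermost carpet and the carpets of the terminal loops of discrete half-length more than $m$. It is a skeleton, and it contains all marked points. Its complement is covered by the cells and the selected holes.

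We claim that, except with probability $o(p^{-a})$, a ball of radius $2R$ meets at most $j_0$ of these loops, for some constant $j_0$. This event concerns only the continuum surface and the exploration outside the selected holes. To estimate its probability we may therefore continue the joint exploration exhaustively inside the selected holes. Then Lemma \ref{lem:transfer} gives a discrete ball of radius $\la R$ that touches the same loops, and the claim follows from Lemma \ref{lem:arms}.

Let $\mathcal N$ be the $t$-neighbourhood of $S$. After rescaling, Proposition \ref{prop:remove} shows that every path $P$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:remove}
D(x,y)\le(1+p^{-\eps})\,|P\setminus\mathcal N|+p^{-\eps}|P|+2R .
\end{equation}

\emph{A crude bound.} Suppose that two marked points are joined, on either side, by a path of length $\lambda$ that does not enter a bad hole. Then
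\begin{equation}\label{eq:crude}
\text{their partners are at distance }\la\lambda+\ell^s .
\end{equation}
The proof is that of Lemma \ref{lem:transfer}, with one more kind of link. The outer side of a selected loop is covered by cells. So when the path leaves a cell for the last time, it either continues in another cell or makes an excursion in a selected hole that ends at a new cell. We bound these excursions, which are disjoint parts of the path, by \eqref{eq:hole}.

Consider now a geodesic between marked points, on either side. If it enters a bad hole, remove the part between its first and last visits to that hole. The partners of the two ends of this part are at distance $\la m^s$, by Lemma \ref{lem:cont} or Proposition \ref{prop:crude}. This happens at most $j$ times. It is thus enough to prove \eqref{eq:H}, with an additive error $\la m^s$, for geodesics that do not enter bad holes.

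\emph{The upper bound.} Let $P$ be a continuum geodesic. By \eqref{eq:remove},
\[
|P\cap\mathcal N|\le2p^{-\eps}|P|+2R .
\]
An excursion of $P$ in a cell has both ends in $Z_i$, so it has length $\la\ell^s$ and stays in $\mathcal N$. Hence $P$ leaves $\mathcal N$ only during excursions in selected holes. There are at most $|P|/t$ excursions that do so, and we apply \eqref{eq:hole} to them. We apply \eqref{eq:crude} to the pieces in between, which lie in $\mathcal N$. The graph distance between the partners of the endpoints is then at most
\[
(\kappa+p^{-\eps})|P|+p^{o(1)}\bigl(|P\cap\mathcal N|+\ell^s(1+|P|/t)\bigr)\le(\kappa+p^{-\eps})|P|+p^{o(1)}R .
\]

\emph{The lower bound.} Consider a discrete geodesic of length $\lambda$, and put $t_1=(t\ell^s)^{1/2}$. To each of its excursions in selected holes that has length at least $t_1$, associate the continuum path given by \eqref{eq:hole}. These paths have total length at most $(\kappa+p^{-\eps})\lambda$.

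The other excursions, in selected holes or in cells, are shorter than $t_1$. So the rest of the geodesic can be cut at marked points into $O(1+\lambda/t_1)$ pieces of length at most $2t_1$. By \eqref{eq:crude}, the partners of the ends of a piece are joined by a path of length $\la t_1$. This path starts on $S$ and is shorter than $t$, so it stays in $\mathcal N$.

Concatenating, we obtain a continuum path $P$ between the partners of the endpoints, with
\[
|P\setminus\mathcal N|\le(\kappa+p^{-\eps})\lambda\qquad\text{and}\qquad|P|\la\lambda+t_1 .
\]
By \eqref{eq:remove}, these partners are at distance at most $(\kappa+p^{-\eps})\lambda+3R$.

All the events that we excluded, and the mass added to turn $\QQ$ into a coupling, have total probability $o(p^{-a})$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Iterate Proposition \ref{prop:renorm}. Each step replaces $p$ by a number between $p^{1-2\tau}$ and $p^{1-\tau}$, so the terms $p^{-\eps}$ have a bounded sum. The iteration stops in a fixed finite range of large values, where $\kappa(\cdot)$ is finite by \eqref{eq:apriori}. Hence $\kappa(p)$ is bounded for large $p$.

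Use the coupling of Proposition \ref{prop:renorm}. Let each vertex correspond to the partner of a nearest marked vertex, and each point of $\disk_{2p}$ to the partner of a nearest marked point. By Lemma \ref{lem:exh}(ii), condition (A) and \eqref{eq:small}, all points on both sides are within distance $o(p^s)$ of a marked point, in probability. So \eqref{eq:H} extends to all corresponding pairs, with an additive error $o(p^s)$. Rescaling $\disk_{2p}$ to $\disk_1$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Sample a dense sequence of points from the area measure of $\disk_1$, and choose corresponding vertices. By Theorem \ref{thm:main}, the array of their rescaled graph distances is tight. Any subsequential limit, taken jointly with the disk and the points, lies between $\kappa^{-1}D$ and $\kappa D$. It therefore extends to a metric $\widetilde D$ on $\disk_1$ with the same bounds.

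By the upper bound in Theorem \ref{thm:main}, the vertices corresponding to a finite $\delta$-net of $\disk_1$ form a $(\kappa\delta+o(1))$-net of the rescaled map. This gives Gromov--Hausdorff convergence to $(\disk_1,\widetilde D)$ along the subsequence. Topology and Hausdorff dimension are bi-Lipschitz invariants. The interior of $\disk_1$ has dimension $d_\gamma$ \cite{GP}, and its boundary has dimension at most $d_\gamma/2$ by Lemma \ref{lem:cont}.
\end{proof}

\end{document}
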